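\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\setenumerate{label=\textup{(}\roman*\textup{)}}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\HK}{\operatorname{HK}}
\newcommand{\poly}{\operatorname{poly}}
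\newcommand{\cube}[1]{\{0,1\}^{#1}}

\title[Periodic nilsequences of small dimension]{Polynomial correlation with periodic nilsequences of almost optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manners showed that a bounded function on $\ZZ/N\ZZ$ with Gowers $U^{s+1}$ norm at least $\delta$ correlates with an $N$-periodic nilsequence. The quantitative inverse theorem of Leng, Sah and Sawhney gives quasipolynomial correlation, on a nilmanifold of dimension $\log^{O_s(1)}(1/\delta)$.

We show, for every $s$ and every $\eps>0$, that a single periodic nilsequence achieves polynomial correlation $\delta^{O_{s,\eps}(1)}$ on a nilmanifold of dimension $O_{s,\eps}(\log^{s-1+\eps}(1/\delta))$. The exponent $s-1$ cannot be lowered. As in Manners's theorem, the remaining complexity parameters are bounded independently of $N$ but are not estimated.

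The main tool is a higher degree analogue of the weak polynomial Freiman--Ruzsa theorem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The inverse theorem of Green, Tao and Ziegler \cite{gtz} says that a bounded function on an interval with large Gowers norm correlates with a nilsequence. Our starting point is its version for cyclic groups, due to Manners \cite[Theorem 1.4]{manners}.\footnote{We use quotients $G/\Gamma$, whereas \cite{manners} uses $\Gamma\backslash G$. Inversion in $G$ converts one convention to the other.}

\begin{theorem}
\label{thm:manners}
Let $s\ge1$ and $\delta>0$. There is a finite collection of filtered nilmanifolds of degree $s$ with the following property. If $f\colon\ZZ/N\ZZ\to\CC$ is $1$-bounded and $\|f\|_{U^{s+1}}\ge\delta$, then
\[
 \big|\EE_{x\in\ZZ/N\ZZ}\,f(x)\overline{F(p(x)\Gamma)}\big|\gg_{s,\delta}1
\]
for some $G/\Gamma$ in the collection, some polynomial map $p\colon\ZZ\to G$ with $p(x+N)\Gamma=p(x)\Gamma$ for all $x$, and some $1$-bounded $O_{s,\delta}(1)$-Lipschitz function $F$ on $G/\Gamma$.
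\end{theorem}

Candela and Sisask \cite{cs} had obtained this, under a condition on $N$, from work of Szegedy. It has recently been extended to all finite abelian groups by Candela, Gonz\'alez-S\'anchez and Szegedy \cite{cgs}.

We are concerned with two quantities that these results leave unspecified: the size of the correlation, and the dimension of $G$. For prime $N$, Manners \cite{manners-quant} bounded the dimension polynomially in $1/\delta$, with doubly exponential bounds for the other parameters. The strongest result in the literature for general $s$ is due to Leng, Sah and Sawhney \cite[Theorem 1.2]{lss}. It is stated for intervals, and gives dimension $\log^{O_s(1)}(1/\delta)$ and correlation $\exp(-\log^{O_s(1)}(1/\delta))$, with quasipolynomial complexity and Lipschitz constant. Polynomial correlation on its own follows easily from the regularity lemma \cite{gt}, but that argument combines many nilsequences and loses control of the dimension.

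We will obtain essentially the best bounds for both quantities at once. By a \emph{nilmanifold} we mean a quotient $X=G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. It carries its Haar probability measure $\mu$ and a fixed Riemannian metric.

\begin{definition}
A \emph{periodic nilsequence} on $G/\Gamma$ is a function $\psi$ on $\ZZ/N\ZZ$ of the form $\psi(x)=F(g^x\Gamma)$, where $g\in G$, $g^N\in\Gamma$ and $F\colon G/\Gamma\to[-1,1]$. We call it \emph{$K$-Lipschitz} if $F$ is.
\end{definition}

The map $p(x)=g^x$ is then periodic in the sense of Theorem \ref{thm:manners}.

\begin{theorem}[Main theorem]
\label{thm:main}
Let $s\ge1$ and $\eps>0$. There is a constant $C=C(s,\eps)$, and for each $0<\delta\le1/2$ a finite collection $\cM_{s,\eps,\delta}$ of $s$-step nilmanifolds of dimension at most
\[
 C\log^{s-1+\eps}(1/\delta),
\]
with the following property. Let $N\ge1$, and let $f\colon\ZZ/N\ZZ\to\CC$ be $1$-bounded with $\|f\|_{U^{s+1}}\ge\delta$. Then there is an $O_{s,\eps,\delta}(1)$-Lipschitz periodic nilsequence $\psi$ on a member of $\cM_{s,\eps,\delta}$ such that
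\begin{enumerate}
\item $|\EE_x f(x)\psi(x)|\ge\delta^C$;
\item $|\EE_x f'(x)\psi(x)|\le\|f'\|_{U^{s+1}}+\delta^C/2$ for every $1$-bounded $f'\colon\ZZ/N\ZZ\to\CC$.
\end{enumerate}
\end{theorem}

Part (ii) says that $\psi$ is an obstruction to uniformity with only polynomial loss: any $1$-bounded function with the correlation in (i) has norm at least $\delta^C/2$. The constant function $\delta$ shows that the correlation cannot be better than polynomial. In Section \ref{sec:example} we check that dimension $\gg_s\log^{s-1}(1/\delta)$ is needed even for the conclusion of Theorem \ref{thm:manners}. Embedding $[N]$ in $\ZZ/2N\ZZ$ gives the same correlation and dimension in the inverse theorem for intervals.

\begin{remark}
Ideally one would have $\eps=0$, and good bounds for the complexity of the nilmanifolds and for the Lipschitz constant. We prove neither. In particular, Theorem \ref{thm:main} improves on \cite{lss} in correlation and dimension, but does not replace it in applications that need those other bounds.
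\end{remark}

We deduce Theorem \ref{thm:main} from a statement about functions on a nilmanifold. For $H\le G$ and $\Phi\subseteq\cube k$, let $H[\Phi]\le G^{\cube k}$ consist of the tuples equal to a single element of $H$ on $\Phi$ and to the identity elsewhere. A \emph{facet} is a face of codimension one. Let $G^{[k]}$ be generated by the groups $G[\Phi]$ with $\Phi$ a facet, and let $\mu^{[k]}$ be Haar measure on the corresponding subnilmanifold of $X^{\cube k}$, whose points we call \emph{$k$-cubes}. Following Host and Kra \cite{hk}, put
\[
 \|F\|_{U^k(X)}^{2^k}=\int\prod_{\omega\in\cube k}\cC^{|\omega|}F(x_\omega)\,d\mu^{[k]}(x),
\]
where $\cC$ is complex conjugation. For a rational normal subgroup $H$, let $\Pi_H$ be the conditional expectation onto $X/H=G/H\Gamma$.

\begin{theorem}
\label{thm:factor}
Let $k\ge2$, $\eps>0$ and $0<\delta\le1/2$. Let $F$ be a $1$-bounded measurable function on a nilmanifold $X=G/\Gamma$, with $\|F\|_{U^k(X)}\ge\delta$. Then $G$ has a rational normal subgroup $H$ such that
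\[
 \dim(G/H)\ll_{k,\eps}\log^{k-2+\eps}(1/\delta)\qquad\text{and}\qquad\|\Pi_HF\|_2\ge\delta^{O_{k,\eps}(1)}.
\]
\end{theorem}

The bounds do not depend on $X$ at all, so a purely qualitative regularity lemma will be enough to transfer them to $\ZZ/N\ZZ$. They come from the next result.

\begin{theorem}
\label{thm:approx}
Let $j\ge0$, $\eps>0$ and $0<\eta\le1/2$. Let $\phi$ be a measurable map from a subset $Y$ of a nilmanifold to a finite-dimensional real vector space. Suppose that
\[
 \mu^{[j+1]}\Big\{x\in Y^{\cube{j+1}}:\sum_\omega(-1)^{|\omega|}\phi(x_\omega)=0\Big\}\ge\eta .
\]
Then there is a linear subspace $V$ such that
\[
 \dim V\ll_{j,\eps}\log^{j+\eps}(1/\eta)\qquad\text{and}\qquad\mu(\phi^{-1}(V))\ge\eta^{O_{j,\eps}(1)}.
\]
\end{theorem}

For $j=1$ this is, apart from the $\eps$, an analogue of the weak polynomial Freiman--Ruzsa theorem over $\ZZ$ of Gowers, Green, Manners and Tao \cite{ggmt,gmt}. Our proof does not use that theorem, although it too begins by passing to an extremal configuration. Theorem \ref{thm:factor} follows from Theorem \ref{thm:approx} by degree lowering with dual functions, a strategy due to Peluse and Prendiville \cite{pp}.

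\section{Box seminorms}
\label{sec:box}

Apart from lattices, all subgroups below are closed, connected and rational. Such subgroups correspond to Lie subalgebras defined over $\QQ$. They are therefore preserved by intersections, joins, commutators and normal closures, and by images and preimages under homomorphisms that map lattice into lattice. For these facts, and for the Zariski density of lattices, see \cite[Chapter II]{rag}.

A subgroup $L$ of a power of $G$ defines a subnilmanifold $X_L$ of the same power of $X$. A surjective homomorphism that maps lattice into lattice sends Haar measure to Haar measure. The operator $\Pi_H$ is the orthogonal projection onto the $H$-invariant functions. We write $\Delta H$ for the diagonal copy of $H$ in a power of $G$.

Given normal subgroups $H_1,\dots,H_b$ of $G$, let $G(H_1,\dots,H_b)\le G^{\cube b}$ be generated by $\Delta G$ and the groups $H_l[\{\sigma_l=1\}]$. It also contains each $H_l[\{\sigma_l=0\}]$. Put
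\[
 F^{[b]}(x)=\prod_{\sigma\in\cube b}\cC^{|\sigma|}F(x_\sigma),\qquad
 \|F\|_{H_1,\dots,H_b}^{2^b}=\int_{X_{G(H_1,\dots,H_b)}}F^{[b]} .
\]
When all $H_l$ equal $H$ we write $G(H;b)$ and $\|F\|_{H;b}$. Thus $G(H;0)=G$ and $\|F\|_{G;k}=\|F\|_{U^k(X)}$. These are versions of Host's box seminorms \cite{host}; see \cite{kks} for related seminorms for nilpotent actions. They have the usual properties.

\begin{lemma}
\label{lem:box}
Let all the functions below be $1$-bounded.
\begin{enumerate}
\item Let $\tilde H$ be the normal closure of $\Delta H_b$ in $\tilde G=G(H_1,\dots,H_{b-1})$. Haar measure on $X_{G(H_1,\dots,H_b)}$ is the relatively independent square of Haar measure on $X_{\tilde G}$ over $X_{\tilde G}/\tilde H$. Hence
\[
 \|F\|_{H_1,\dots,H_b}^{2^b}=\|\Pi_{\tilde H}F^{[b-1]}\|_2^2 ,
\]
and shrinking any $H_l$ does not decrease the seminorm.
\item On $X_{G(H_1,\dots,H_b)}$ we have $|\int\prod_\sigma F_\sigma(x_\sigma)|\le\prod_\sigma\|F_\sigma\|_{H_1,\dots,H_b}$.
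\item If $F_l$ is $H_l$-invariant for each $l$, then $|\int_X FF_1\cdots F_b|\le\|F\|_{H_1,\dots,H_b}$.
\item If $\pi\colon G\to G'$ is a surjective homomorphism with $\pi(\Gamma)\subseteq\Gamma'$, then $\|F\circ\pi\|_{H_1,\dots,H_b}=\|F\|_{\pi H_1,\dots,\pi H_b}$.
\item If $L\le G^{\cube k}$ contains $G[\Phi]$ for every facet $\Phi$, then
\[
 \Big|\int_{X_L}\prod_\omega F_\omega(x_\omega)\Big|\le\min_\omega\|F_\omega\|_{U^k(X)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Inspection of the generators gives $G(H_1,\dots,H_b)=\{(g,hg):g\in\tilde G,\ h\in\tilde H\}$. Its Haar measure is supported on pairs in a common $\tilde H$-orbit and is invariant under $1\times\tilde H$. This gives (i), since the definition is symmetric in the $H_l$. Part (ii) follows by applying Cauchy--Schwarz once in each direction.

For (iii), note that $x_{e_l}\in H_lx_0$ on $X_{G(H_1,\dots,H_b)}$. Apply (ii) with $F$ at $0$, with $F_l$ at $e_l$, and with $1$ elsewhere. Part (iv) holds because $\pi$ maps the one cube group onto the other.

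For (v), the normal closure $K_l$ of $G[\{\omega_l=0\}]$ in $L$ fixes every coordinate with $\omega_l=1$. So (iii), applied on $X_L$, bounds the integral by $\|F_0(x_0)\|_{K_1,\dots,K_k}$. By (iv) this equals $\|F_0\|_{U^k(X)}$. The other vertices are symmetric.
\end{proof}

\section{Deduction of Theorem \ref{thm:main}}
\label{sec:deduction}

Put $k=s+1$. Filtered nilmanifolds in this section are as in \cite{gt}; in particular $G=G_0=G_1$. We first extract what we need from Manners's construction of periodic nilsequences.

\begin{lemma}
\label{lem:lift}
Let $G/\Gamma$ be a filtered nilmanifold of degree $s$, and let $\rho\colon\RR/\ZZ\to[0,1]$ be smooth and supported on $[0,1/2]$. There is an $s$-step nilmanifold $Z$, of dimension at most $(s+1)\dim G+1$, with the following property. For every $N$, every polynomial map $p$ and every $K$-Lipschitz $F\colon G/\Gamma\to[-1,1]$, each translate of
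\[
 x\mapsto\rho(x/N)\,F(p(x\bmod N)\Gamma)
\]
is an $O_{K,G/\Gamma,\rho}(1)$-Lipschitz periodic nilsequence on $Z$. Here $x\bmod N\in\{0,\dots,N-1\}$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.5]{manners} and its proof in \cite[Section 3]{manners}. These provide a lattice $\hat\Gamma$ in $\hat G=\poly(\RR,G)\rtimes\RR$, and a filtration of degree $s$ on $\hat G$ whose term $\hat G_1$ is rational, normal and $s$-step nilpotent. In our convention, they express the displayed function as $\hat F(q^{-1}a^{-x}\hat\Gamma)$. Here $\hat F$ is $[-1,1]$-valued with bounded Lipschitz constant, $q\in\hat G$, and $a=(\mathrm{id},1/N)\in\hat G_1$ satisfies $a^N\in\hat\Gamma$.

So each translate has the form $\hat F(h^xz)$, where $h=q^{-1}a^{-1}q\in\hat G_1$ and $h^Nz=z$. Write $z=c\hat\Gamma$ with $c$ in a fixed compact set, and put $g=c^{-1}hc$. Then $g\in\hat G_1$, $g^N\in\hat\Gamma$ and $\hat F(h^xz)=\hat F(cg^x\hat\Gamma)$. Take $Z=\hat G_1/(\hat G_1\cap\hat\Gamma)$.
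\end{proof}

Next we recall the regularity and counting lemmas of Green and Tao \cite[Theorems 1.2 and 1.11]{gt}. Identify $\ZZ/N\ZZ$ with $[N]$. Given $f\colon[N]\to[-1,1]$, a number $\tau>0$ and a growth function $\cF$, the regularity lemma applied to $(1+f)/2$ gives $M=O_{s,\tau,\cF}(1)$ and a decomposition
\begin{equation}
\label{eq:reg}
 f=F_*\circ\bw+f_{\rm sml}+f_{\rm unf},\qquad \bw(x)=(p(x)\Gamma,\ x\bmod q,\ x/N).
\end{equation}
Here $X=G/\Gamma$ is a filtered nilmanifold of degree $s$ and complexity at most $M$, $q\le M$, and $p$ is an $(\cF(M),N)$-irrational polynomial map. The function $F_*$ is $O(M)$-Lipschitz, and by truncation we may take it to be $[-1,1]$-valued. The errors satisfy
\[
 |f_{\rm sml}|\le2,\qquad\|f_{\rm sml}\|_2\le\tau,\qquad\|f_{\rm unf}\|_{U^k[N]}\le2/\cF(M).
\]

Put $W=X\times\ZZ/q\ZZ\times\RR/\ZZ$, and call its last coordinate $t$. Let $\HK^k(G)$ be generated by the tuples $(g^{P(\omega)})_{\omega\in\cube k}$, where $i\ge1$, $g\in G_i$ and $P$ is a real polynomial of degree at most $i$. It contains $G[\Phi]$ for every facet $\Phi$. Let $\lambda$ be the measure on $W^{\cube k}$ that is the product of Haar measure on $X_{\HK^k(G)}$ and the uniform measure on parallelepipeds in $\ZZ/q\ZZ\times\RR/\ZZ$. For Lipschitz functions $F_\omega$ on $W$ supported in $0<t<1/2$, the counting lemma gives
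\begin{equation}
\label{eq:count}
 \EE_{x\in\ZZ/N\ZZ,\ h\in(\ZZ/N\ZZ)^k}\prod_\omega F_\omega(\bw(x+\omega\cdot h))=\int\prod_\omega F_\omega(w_\omega)\,d\lambda+o(1).
\end{equation}
The error tends to $0$ as $\cF(M),N\to\infty$ with $M$ and the Lipschitz norms fixed. Indeed, a parallelepiped in $\ZZ/N\ZZ$ with vertices in $(0,N/2)$ is a parallelepiped in $\ZZ$, and similarly for $\RR/\ZZ$. One splits the range of $(x,h)$ into small boxes and residue classes modulo $q$, and applies the counting lemma to each piece. The system of forms is translation-invariant, so it has the flag property required in the revised version of \cite{gt}.

The analogue of \eqref{eq:count} holds for the single form $x$. It also holds for two parallelepipeds $x+\omega\cdot h$ and $x+\omega\cdot h'$ sharing the vertex $x$, with $\lambda$ replaced by its relatively independent square over $w_0$. This is because the $i$th powers of these forms span the pairs of polynomials of degree at most $i$ that agree at $0$. Their Leibman group is therefore the fibre product of two copies of $\HK^k(G)$ over that vertex.

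Put $I=[1/5,1/4]$. Theorem \ref{thm:factor} enters through the following lemma.

\begin{lemma}
\label{lem:replace}
Let $F\colon W\to[-1,1]$ be supported on $t\in I$, and suppose $\int\prod_\omega F(w_\omega)\,d\lambda\ge\eta$, where $0<\eta\le1/2$. Then there are a normal subgroup $H$ of $G$, of codimension $O_{s,\eps}(\log^{s-1+\eps}(1/\eta))$, and $H$-invariant Lipschitz functions $F_\omega\colon W\to[-1,1]$ supported on $t\in I$, such that
\[
 \int F(w_0)\prod_{\omega\ne0}F_\omega(w_\omega)\,d\lambda\ge\eta^{O_{s,\eps}(1)}.
\]
\end{lemma}

\begin{proof}
We first compare $W$ with the connected nilmanifold $X'=X\times(\RR/\ZZ)^2$. Given a function $D$ on $W$, define $D'$ on $X'$ by
\[
 D'(z,(a+u)/q,t)=1_{|u|<1/4}\,D(z,a,t)\qquad(a\in\ZZ/q\ZZ,\ |u|\le1/2).
\]
Define $\lambda'$ as we did $\lambda$, with $\RR/\ZZ$ in place of $\ZZ/q\ZZ$. Suppose the points $(a_\omega+u_\omega)/q$ form a parallelepiped and all $|u_\omega|<1/4$. The alternating sum of the $u_\omega$ over a $2$-face is an integer of modulus less than $1$, so it vanishes. Thus $(u_\omega)$ and $(a_\omega)$ are both parallelepipeds. It follows that
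\begin{equation}
\label{eq:connected}
 \int\prod_\omega D_\omega'\,d\lambda'=c_k\int\prod_\omega D_\omega\,d\lambda
\end{equation}
for all bounded $D_\omega$, where $c_k>0$ depends only on $k$.

Now start with $F_\omega=F$, and change the functions at the non-zero vertices one at a time. Suppose the current integral is at least $\beta$, with $\beta\le1/2$, and that we are treating the vertex $v$. Put
\[
 D=1_I(t)\,\EE\Big(\prod_{\omega\ne v}F_\omega(w_\omega)\ \Big|\ w_v\Big).
\]
The integral equals $\int F_vD$, so $\|D\|_2\ge\beta$. Putting $D$ in place of $F_v$ makes the integral $\|D\|_2^2\ge\beta^2$. By \eqref{eq:connected} and Lemma \ref{lem:box}(v), $\|D'\|_{U^k(X')}\ge c_k\beta^2$.

Apply Theorem \ref{thm:factor} to $D'$ to obtain $H'\le G\times\RR^2$, and put $H_v=H'\cap G$. This has codimension $O_{s,\eps}(\log^{s-1+\eps}(1/\beta))$ in $G$, and
\[
 \|\Pi_{H_v}D\|_2\ge\|\Pi_{H_v}D'\|_2\ge\|\Pi_{H'}D'\|_2\ge\beta^{O_{s,\eps}(1)}.
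\]
Replace $F_v$ by $\Pi_{H_v}D$. The integral becomes $\|\Pi_{H_v}D\|_2^2$.

After $2^k-1$ steps put $H=\bigcap_vH_v$. Finally, approximate each $F_v$ in $L^2$ by a Lipschitz function on $W/H$ with the required range and support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:factor}]
Since $\psi$ will be real, we may replace $f$ by its real or imaginary part, so that $\|f\|_{U^k}\ge\delta/2$. We may also assume that $N$ is large in terms of $s,\eps,\delta$. Otherwise we take $\psi(x)=\EE_h\prod_{\omega\ne0}f(x+\omega\cdot h)$, which is an $O(N)$-Lipschitz periodic nilsequence on $\RR/\ZZ$ and satisfies (i) and (ii).

Fix a smooth $\rho\colon\RR/\ZZ\to[0,1]$ supported on $I$, with maximum $1$, and write $\rho_N(x)=\rho(x/N)$. Put $A=\sum_m|\hat\rho(m)|\ge1$. The Gowers norms with $k\ge2$ are invariant under modulation, so multiplication by $\rho_N$ increases them by a factor of at most $A$. The average of the translates of $\rho_N$ is a constant $\gg1$. Hence, after translating $f$, we may assume $\|\rho_Nf\|_{U^k}\gg\delta$. Lemma \ref{lem:lift} will allow us to undo this translation.

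Let $C$ be large in terms of $s$ and $\eps$, and put $\tau=\delta^C/100$. Take the decomposition \eqref{eq:reg}, with $\cF$ to be chosen, and put $F=\rho(t)F_*$, regarded as a function on $W$. Since $\rho_N$ is supported in $(0,N/2)$,
\[
 \|\rho_Nf_{\rm unf}\|_{U^k(\ZZ/N\ZZ)}\ll_s\|f_{\rm unf}\|_{U^k[N]}=o(1).
\]
Also $\|\rho_Nf_{\rm sml}\|_{U^k}\ll\tau^{1/2^k}$. So \eqref{eq:count} gives
\begin{equation}
\label{eq:large}
 \int\prod_\omega F(w_\omega)\,d\lambda\ge\delta^{C_0}
\end{equation}
for some $C_0=C_0(s)\ge1$. Take $H$ and $F_\omega$ from Lemma \ref{lem:replace}, and put
\[
 \Psi_0=\EE\Big(\prod_{\omega\ne0}F_\omega(w_\omega)\ \Big|\ w_0\Big),\qquad
 \cD(x)=\EE_h\prod_{\omega\ne0}F_\omega(\bw(x+\omega\cdot h)).
\]
If $C$ is large enough, then $\int F\Psi_0\ge3A\delta^C$. The function $\Psi_0$ is $H$-invariant, because $\lambda$ is invariant under $\Delta H$. It is supported on $t\in I+I-I=[3/20,3/10]$. Choose an $H$-invariant Lipschitz function $\Psi\colon W\to[-1,1]$, supported on the same range of $t$, with $\|\Psi-\Psi_0\|_2\le\tau$.

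These choices can be made uniformly. For given $M$ there are finitely many $X$ and $q$, up to isomorphism. For each of them, the possible $F$ satisfying \eqref{eq:large} form a totally bounded set in the uniform norm. We make the choices only for the members of a finite $\tau$-net, and use for $F$ those of a nearest member. Then $(X,q,H,(F_\omega),\Psi)$ belongs to a finite list depending only on $s,\eps,\delta,M$, and we still have $\int F\Psi_0\ge2A\delta^C$. We can therefore choose $\cF$, and then a lower bound for $N$, so that every $o(1)$ term in this proof is at most $\tau^2$.

Expanding the square and using \eqref{eq:count} and its two analogues gives
\begin{equation}
\label{eq:close}
 \EE_x|\Psi(\bw(x))-\cD(x)|^2=\|\Psi-\Psi_0\|_2^2+o(1)\le(2\tau)^2 .
\end{equation}
The Gowers--Cauchy--Schwarz inequality gives $|\EE\,u\cD|\le\|u\|_{U^k}$ for every function $u$. Thus, by \eqref{eq:reg} and \eqref{eq:count},
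\begin{equation}
\label{eq:correlation}
 \EE\,\rho_Nf\cD\ge\int F\Psi_0-\tau-o(1)\ge2A\delta^C-2\tau .
\end{equation}
Put $\psi=A^{-1}\rho_N\cdot(\Psi\circ\bw)$. Then \eqref{eq:close} and \eqref{eq:correlation} give (i). For $1$-bounded $f'$ we have
\[
 |\EE f'\psi|\le A^{-1}\|\rho_Nf'\|_{U^k}+2\tau\le\|f'\|_{U^k}+\delta^C/2,
\]
which is (ii).

Finally, embed $\ZZ/q\ZZ$ in $\RR/\ZZ$ and extend $\Psi$ by linear interpolation. Then $\Psi\circ\bw$ is a polynomial nilsequence of degree $s$ on $(X/H)\times(\RR/\ZZ)^2$. This nilmanifold has dimension $O_{s,\eps}(\log^{s-1+\eps}(1/\delta))$. Both it and $\Psi$ come from a finite list, since $M=O_{s,\eps,\delta}(1)$. Lemma \ref{lem:lift} now shows that every translate of $\psi$ is a periodic nilsequence of the required kind.
\end{proof}

\section{The proof of Theorem \ref{thm:factor}}
\label{sec:factor}

In this section we assume Theorem \ref{thm:approx}. Implied constants depend only on $k$ and $\eps$. Consider the following assertion, for $1\le b\le k$.
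\begin{quote}
$\mathrm Q(b)$: for all $X$, $F$ and $\delta$ as in Theorem \ref{thm:factor}, there is a normal subgroup $H$ of codimension $O(\log^{k-2+\eps}(1/\delta))$ with $\|F\|_{H;b}\ge\delta^{O(1)}$.
\end{quote}
The assertion $\mathrm Q(k)$ holds with $H=G$, and $\mathrm Q(1)$ is the theorem. So we assume $\mathrm Q(b)$ for some $b\ge2$, and prove $\mathrm Q(b-1)$.

The idea is that $\mathrm Q(b)$ supplies large Fourier coefficients of $F^{[b-2]}$ along the orbits of a certain group. We will show that their frequencies satisfy the hypothesis of Theorem \ref{thm:approx}, and then pass to a subgroup on which many of them vanish.

\subsection*{Step 1: inserting dual functions}

We claim that for each non-zero $\omega\in\cube k$ there are a $1$-bounded function $D_\omega$ and a normal subgroup $H_\omega$ of codimension $O(\log^{k-2+\eps}(1/\delta))$ such that
\begin{equation}
\label{eq:duals}
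 \Big|\int F(x_0)\prod_{\omega\ne0}D^*_\omega(x_\omega)\,d\mu^{[k]}\Big|\ge\delta^{O(1)}.
\end{equation}
Here
\[
 D_\omega^*(x)=\EE\Big(\prod_{\sigma\ne0}\cC^{|\sigma|}D_\omega(y_\sigma)\ \Big|\ y_0=x\Big),
\]
with $y$ Haar distributed on $X_{G(H_\omega;b)}$.

To see this, start with the integral defining $\|F\|_{U^k(X)}^{2^k}$ and argue as in Lemma \ref{lem:replace}. Suppose the current integral has modulus at least $\beta$. Let $D_\omega$ be the conditional expectation, given $x_\omega$, of the product of the functions at the other vertices. Then $\|D_\omega\|_2\ge\beta$. Putting $\overline{D_\omega}$ at $\omega$ and using Lemma \ref{lem:box}(ii) shows that $\|D_\omega\|_{U^k(X)}\ge\beta^2$. Now $\mathrm Q(b)$ gives $H_\omega$ with
\[
 \int D_\omega D_\omega^*=\|D_\omega\|_{H_\omega;b}^{2^b}\ge\beta^{O(1)}.
\]
We put $D_\omega^*$ at $\omega$ and move to the next vertex. This proves the claim. Set $H=\bigcap_{\omega\ne0}H_\omega$.

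\subsection*{Step 2: Cauchy--Schwarz}

Let $\bG$ be the group of tuples $(g,(g^\omega)_{\omega\ne0})$ with
\[
 g\in G^{[k]},\qquad g^\omega\in G(H_\omega;b),\qquad g_0^\omega=g_\omega .
\]
Write the points of $X_{\bG}$ as $(x,(y^\omega))$. The group $\bG$ projects onto $G^{[k]}$. For each $\omega\ne0$ it contains the kernel of the projection $G(H_\omega;b)\to G$ to the vertex $0$, acting on $y^\omega$ alone. Averaging over this kernel is conditional expectation on $y^\omega_0=x_\omega$. So the integral in \eqref{eq:duals} equals
\begin{equation}
\label{eq:big}
 \int_{X_{\bG}}F(x_0)\prod_{\omega\ne0}\prod_{\sigma\ne0}\cC^{|\sigma|}D_\omega(y^\omega_\sigma).
\end{equation}

Let $T\le G^{[k]}$ be generated by the groups $H[\Phi]$ with $\Phi$ a facet. For $1\le l\le b-1$, embed $T$ in $\bG$ by sending $t$ to the tuple with $g=t$ and
\[
 g^\omega_\sigma=t_\omega\ \text{ if }\sigma_l=0,\qquad g^\omega_\sigma=\mathrm{id}\ \text{ if }\sigma_l=1 .
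\]
Let $K_l$ be the normal closure of the image. It fixes $y^\omega_\sigma$ whenever $\sigma_l=1$, and every $\sigma\notin\{0,e_b\}$ has $\sigma_l=1$ for some $l\le b-1$. By Lemma \ref{lem:box}(iii), the modulus of \eqref{eq:big} is at most
\[
 \Big\|F(x_0)\prod_{\omega\ne0}\overline{D_\omega(y^\omega_{e_b})}\Big\|_{K_1,\dots,K_{b-1}}.
\]

Let $L\le G^{\cube k}$ be the image of $\bG$ under the projection to $(g_0,(g^\omega_{e_b})_{\omega\ne0})$. Taking each $g^\omega$ diagonal shows that $L$ contains $G^{[k]}$. Taking one $g^\omega$ in $H[\{\sigma_b=1\}]$ shows that $L$ contains $H[\{\omega\}]$ for $\omega\ne0$. The same holds for $\omega=0$, since $\Delta H\le L$. Each $K_l$ projects onto the normal closure $K$ of $T$ in $L$. Put $F_0=F$, and $F_\omega=\overline{D_\omega}$ for $\omega\ne0$. By Lemma \ref{lem:box}(iv) we have, on $X_L$,
\begin{equation}
\label{eq:onL}
 \Big\|\bigotimes_\omega F_\omega\Big\|_{K;b-1}\ge\delta^{O(1)}.
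\end{equation}

Now put
\[
 \tilde G=G(H;b-2),\qquad\tilde X=X_{\tilde G},\qquad\tilde L=L(K;b-2),\qquad\tilde F_\omega=F_\omega^{[b-2]}.
\]
Let $\tilde H$ be the normal closure of $\Delta H$ in $\tilde G$, and $\tilde K$ that of $\Delta K$ in $\tilde L$. All coordinates of elements of $K$ lie in $H$, so we may regard $\tilde L$ as a subgroup of $\tilde G^{\cube k}$. By Lemma \ref{lem:box}(i), the bound \eqref{eq:onL} says that
\begin{equation}
\label{eq:tilde}
 \Big\|\Pi_{\tilde K}\bigotimes_\omega\tilde F_\omega\Big\|^2_{L^2(X_{\tilde L})}\ge\eta
\end{equation}
for some $\eta$ with $\delta^{O(1)}\le\eta\le1/2$.

For every facet $\Phi$ of $\cube k$ and every $\omega\in\Phi$, we have
\begin{equation}
\label{eq:inclusions}
 \tilde G[\Phi]\le\tilde L,\qquad\tilde H[\{\omega\}]\le\tilde L,\qquad
 \tilde H[\Phi]\le\tilde K,\qquad[\tilde H,\tilde H][\{\omega\}]\le\tilde K .
\end{equation}
The first inclusion is checked on generators, using $G[\Phi]\le L$ and $H[\Phi]\le K$. The second and third follow from $H[\{\omega\}]\le L$ and $H[\Phi]\le K$, on conjugating by $\tilde G[\Phi]$. The fourth follows from the second and third by taking commutators, because $\tilde K$ is normal in $\tilde L$.

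\subsection*{Step 3: the frequencies}

Let $A=\tilde H/[\tilde H,\tilde H]$, which is a real vector space. Let $\tilde\Gamma$ be the lattice of $\tilde G$, let $\Lambda$ be the image of $\tilde H\cap\tilde\Gamma$ in $A$, and let $\Lambda^*\subseteq A^*$ be the dual lattice. The group $\tilde G$ acts on $A$ by conjugation, and hence on $A^*$.

Put $u_\omega=\Pi_{[\tilde H,\tilde H]}\tilde F_\omega$. For $z=g\tilde\Gamma\in\tilde X$, the function $a\mapsto u_\omega(az)$ on $A$ is periodic under $g\Lambda$. It therefore has a Fourier series with frequencies $\xi\in g\Lambda^*$. Let $p_\omega(z,\xi)$ be the squared modulus of the coefficient at $\xi$. Then $\sum_\xi p_\omega(z,\xi)\le1$, and
\begin{equation}
\label{eq:parseval}
 \Pi_{\tilde H}\big(u_\omega(a\,\cdot)\,\overline{u_\omega(a'\,\cdot)}\big)(z)=\sum_\xi p_\omega(z,\xi)\,e(\xi(a-a')),
\end{equation}
where $e(t)=e^{2\pi it}$. Choosing $g$ in a Borel fundamental domain indexes the frequencies measurably by $\Lambda^*$.

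Fix the facet $\Phi=\{\omega_k=0\}$, and let $\gamma_R$ be a non-degenerate centred Gaussian measure on $A$, dilated by $R$. By the last two inclusions in \eqref{eq:inclusions}, the projection in \eqref{eq:tilde} is unchanged if we replace $\tilde F_\omega$ by $u_\omega(a\,\cdot)$ for all $\omega\in\Phi$, with a common $a\in A$. Averaging over $a$ gives
\[
 \eta\le\int_{X_{\tilde L}}\Big|\int_A\prod_{\omega\in\Phi}u_\omega(az_\omega)\,d\gamma_R(a)\Big|^2dz .
\]
Expand the square. By the second inclusion in \eqref{eq:inclusions}, we may average each coordinate separately over $\tilde H$ and apply \eqref{eq:parseval}. Since $\int e(\xi(a))\,d\gamma_R(a)\to1_{\xi=0}$ as $R\to\infty$, dominated convergence gives
\begin{equation}
\label{eq:positive}
 \int_{X_{\tilde L}}\ \sum_{\sum_{\omega\in\Phi}\xi_\omega=0}\ \prod_{\omega\in\Phi}p_\omega(z_\omega,\xi_\omega)\,dz\ge\eta .
\end{equation}

The terms with $p_0(z_0,\xi_0)<\eta/2$ contribute at most $\eta/2$, because $\xi_0$ is determined by the other frequencies. For each $z_0$, at most $2/\eta$ values of $\xi_0$ remain. So there are a set $Y\subseteq\tilde X$ and a measurable map $\phi\colon Y\to A^*$ with
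\begin{equation}
\label{eq:heavy}
 p_0(z,\phi(z))\ge\eta/2\qquad(z\in Y),
\end{equation}
such that the terms with $z_0\in Y$ and $\xi_0=\phi(z_0)$ contribute at least $\eta^2/4$ to \eqref{eq:positive}.

For $a\in A$, define $1$-bounded functions
\[
 f_{0,a}(z)=1_Y(z)\,e(\phi(z)(a)),\qquad f_{\omega,a}(z)=\sum_\xi p_\omega(z,\xi)\,e(\xi(a))\quad(\omega\in\Phi\setminus\{0\}).
\]
The contribution just described equals
\[
 \lim_{R\to\infty}\int_A\int_{X_{\tilde L}}\prod_{\omega\in\Phi}f_{\omega,a}(z_\omega)\,dz\,d\gamma_R(a).
\]
By the first inclusion in \eqref{eq:inclusions}, Lemma \ref{lem:box}(v) applies to the projection of $\tilde L$ to the coordinates in $\Phi$. It bounds the inner integral by $\|f_{0,a}\|_{U^{k-1}(\tilde X)}$. By H\"older's inequality,
\begin{align*}
 (\eta^2/4)^{2^{k-1}}&\le\lim_{R\to\infty}\int_A\|f_{0,a}\|_{U^{k-1}(\tilde X)}^{2^{k-1}}\,d\gamma_R(a)\\
 &=\mu_{\tilde X}^{[k-1]}\Big\{z\in Y^{\cube{k-1}}:\sum_\omega(-1)^{|\omega|}\phi(z_\omega)=0\Big\}.
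\end{align*}
Theorem \ref{thm:approx}, with $j=k-2$, now gives a subspace $V\le A^*$ of dimension $O(\log^{k-2+\eps}(1/\delta))$ such that $\phi^{-1}(V)$ has measure at least $\delta^{O(1)}$.

\subsection*{Step 4: the new subgroup}

We need to make $V$ rational and $\tilde G$-invariant. Let $V_0\le V$ be the span of those $\chi\in\Lambda^*$ whose whole orbit $\tilde G\chi$ lies in $V$. The set of such $\chi$ is preserved by $\tilde\Gamma$. The action of $\tilde G$ is polynomial and $\tilde\Gamma$ is Zariski dense, so $V_0$ is $\tilde G$-invariant. For any other $\chi\in\Lambda^*$, the set $\{g:g\chi\in V\}$ is a proper algebraic subset of $\tilde G$, and is therefore null. Hence $\phi^{-1}(V_0)$ and $\phi^{-1}(V)$ have the same measure.

Let $J\le\tilde H$ be the preimage of the annihilator of $V_0$. It is rational, normal in $\tilde G$, and of codimension $\dim V_0$ in $\tilde H$. Averaging over $J$ keeps exactly the frequencies in $V_0$. So, by \eqref{eq:heavy},
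\[
 \|\Pi_JF^{[b-2]}\|_2^2=\int_{\tilde X}\sum_{\xi\in V_0}p_0(z,\xi)\,dz\ge\delta^{O(1)}.
\]
Put $H'=\{h\in H:\Delta h\in J\}$. This is normal in $G$, and has codimension at most $\dim V_0$ in $H$. Its codimension in $G$ is thus $O(\log^{k-2+\eps}(1/\delta))$. The normal closure of $\Delta H'$ in $\tilde G$ lies in $J$, so Lemma \ref{lem:box}(i) gives
\[
 \|F\|_{H';b-1}^{2^{b-1}}\ge\|F\|_{H,\dots,H,H'}^{2^{b-1}}\ge\|\Pi_JF^{[b-2]}\|_2^2\ge\delta^{O(1)},
\]
with $b-2$ copies of $H$ in the second term. This proves $\mathrm Q(b-1)$, and hence Theorem \ref{thm:factor}.\qed

\section{The proof of Theorem \ref{thm:approx}}
\label{sec:approx}

Implied constants now depend only on $j$ and $\eps$. The plan is to restrict to a large part of $Y$ on which small sets rarely contain many vertices of a cube. On the other hand, a polynomial that is very large at one vertex is fairly large at many. Together these facts give strong tail bounds for every linear functional of $\phi$, and the tail bounds limit the dimension.

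We use the following properties of $\mu^{[n]}$. It is invariant under the symmetries of $\cube n$, and projects to $\mu^{[m]}$ on each $m$-face. Any two vertices are independent with law $\mu$. Any vertex and its $n$ neighbours are jointly independent. Each property follows by applying the relevant symmetry or projection to the generators of $G^{[n]}$.

\subsection*{Step 1: cubes of higher dimension}

For $n\ge j+1$, let $\Omega_n$ be the set of $n$-cubes $x$ with vertices in $Y$ for which $\omega\mapsto\phi(x_\omega)$ is a polynomial of degree at most $j$. By hypothesis $\mu^{[j+1]}(\Omega_{j+1})\ge\eta$. We claim that
\begin{equation}
\label{eq:manycubes}
 \mu^{[n]}(\Omega_n)\ge\eta^{O_n(1)} .
\end{equation}

Call two $m$-cubes \emph{parallel} if they lie in the same orbit of the normal closure of $\Delta G$ in $G(G;m)$. By Lemma \ref{lem:box}(i), a random $(m+1)$-cube consists of two independent members of a random parallel class. Corresponding faces of parallel cubes are parallel.

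Let $\alpha=\mu^{[n]}(\Omega_n)$ and $\tau=\alpha/2^{n+1}$. For a $j$-cube $y$ in $Y$, write $\partial\phi(y)=\sum_\omega(-1)^{|\omega|}\phi(y_\omega)$. Call $y$ \emph{popular} if, with probability at least $\tau$, a random cube $y'$ parallel to $y$ lies in $Y$ and has $\partial\phi(y')=\partial\phi(y)$. On the popular members of one parallel class, $\partial\phi$ takes at most $1/\tau$ values. The pairs $(y,y')\in\Omega_{j+1}$ with $y$ unpopular have measure at most $\tau$.

Every $j$-face of an $n$-cube lies in a $(j+1)$-face. So the set $\Omega_n'$ of $x\in\Omega_n$ whose $j$-faces through $0$ are all popular has measure at least $\alpha-2^n\tau=\alpha/2$. Up to sign, the values of $\partial\phi$ on these faces are the degree $j$ coefficients of the multilinear polynomial $P_x(\omega)=\phi(x_\omega)$. Within one parallel class, the members of $\Omega_n'$ therefore have at most $\tau^{-2^n}$ different vectors of degree $j$ coefficients.

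If $x,x'\in\Omega_n'$ are parallel and have the same vector, then $P_x+\omega_{n+1}(P_{x'}-P_x)$ has degree at most $j$. That is, $(x,x')\in\Omega_{n+1}$. By Cauchy--Schwarz,
\[
 \mu^{[n+1]}(\Omega_{n+1})\ge\tau^{2^n}(\alpha/2)^2,
\]
and \eqref{eq:manycubes} follows by induction.

Put $c=9^{-j}/2$ and $L=2(n+1)^{j/2}$. We now fix $n=n(j,\eps)\ge j+1$ so large that $cn/2>1$ and
\begin{equation}
\label{eq:gamma}
 \gamma:=\frac{\log L}{\log(cn/2)}\le\frac{j+\eps}2 .
\end{equation}
We keep the notation $\alpha=\mu^{[n]}(\Omega_n)$, so that $\alpha\ge\eta^{O(1)}$.

\subsection*{Step 2: an extremal choice}

Put $\theta=n/2^n$. For a tuple $B=(B_\omega)_{\omega\in\cube n}$ of subsets of $Y$ of positive measure, define
\[
 \Lambda(B)=\mu^{[n]}\Big(\Omega_n\cap\prod_\omega B_\omega\Big),\qquad R(B)=\Lambda(B)\prod_\omega\mu(B_\omega)^{-\theta}.
\]
By independence, $\Lambda(B)$ is at most the product of the $\mu(B_\omega)$ over any one vertex and its neighbours. The geometric mean of these $2^n$ bounds is $\prod_\omega\mu(B_\omega)^{(n+1)/2^n}$. Hence
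\begin{equation}
\label{eq:ratio}
 R(B)\le\prod_\omega\mu(B_\omega)^{1/2^n}\le1 .
\end{equation}

There is a tuple $B$ with $R(B)\ge\alpha$, such that $R(B')\le R(B)$ whenever $B'_\omega\subseteq B_\omega$ for all $\omega$. To find it, start with $B^0=(Y,\dots,Y)$. Choose $B^{i+1}\subseteq B^i$ with $R(B^{i+1})$ at least $R(B^i)$, and within $2^{-i}$ of the supremum of $R$ over tuples contained in $B^i$. By \eqref{eq:ratio}, the measures of the sets stay bounded below. So the intersection $B$ has $R(B)=\lim R(B^i)$, and is as required. From \eqref{eq:ratio} we also get
\begin{equation}
\label{eq:sizes}
 \mu(B_\omega)\ge\alpha^{2^n},\qquad\Lambda(B)\ge\alpha^{n+1}.
\end{equation}

Let $\PP$ be $\mu^{[n]}$ conditioned on $\Omega_n\cap\prod_\omega B_\omega$. Let $\nu_\omega$ be $\mu$ conditioned on $B_\omega$, and put $\nu=2^{-n}\sum_\omega\nu_\omega$. The extremal property says that, for all measurable sets $S_\omega$,
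\begin{equation}
\label{eq:upper}
 \PP(x_\omega\in S_\omega\text{ for all }\omega)\le\prod_\omega\nu_\omega(S_\omega)^\theta .
\end{equation}
Applying this to the complement of a single set gives
\begin{equation}
\label{eq:lower}
 \PP(x_\omega\in S)\ge1-(1-\nu_\omega(S))^\theta\ge\theta\,\nu_\omega(S).
\end{equation}

\subsection*{Step 3: tail bounds}

Let $P$ be a real polynomial of degree at most $j$ on $\cube n$, and take norms with respect to the uniform probability measure. The Walsh expansion of $P$ has at most $(n+1)^j$ terms, so $\|P\|_\infty\le(n+1)^{j/2}\|P\|_2$. Bonami's inequality \cite[Section 9.1]{odonnell} states that $\|P\|_4^4\le9^j\|P\|_2^4$. By the Paley--Zygmund inequality, $|P|\ge\|P\|_2/2$ at a proportion at least $c$ of the vertices. Thus, for $t>0$,
\begin{equation}
\label{eq:remez}
 \|P\|_\infty>Lt\quad\Longrightarrow\quad|P(\omega)|>t\text{ for at least }c2^n\text{ vertices }\omega .
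\end{equation}

Let $u$ be a linear functional, and put $m(t)=\nu\{|u\circ\phi|>t\}$. Suppose $2^nm(t)\le1$. We apply \eqref{eq:lower}, then \eqref{eq:remez} to $P(\omega)=u(\phi(x_\omega))$, and then \eqref{eq:upper} to each set of at least $c2^n$ vertices. This gives
\[
 \theta\,m(Lt)\le\PP\Big(\max_\omega|u(\phi(x_\omega))|>Lt\Big)\le2^{2^n}\big(2^nm(t)\big)^{cn}.
\]
So there is $\kappa=\kappa(j,\eps)\in(0,1/3)$ such that $m(Lt)\le m(t)^{cn/2}$ whenever $m(t)\le\kappa$. We iterate this, as in the usual proof of Fernique's theorem. After $\lceil\log r/\log(cn/2)\rceil$ steps we obtain
\begin{equation}
\label{eq:tails}
 m(t)\le\kappa\quad\Longrightarrow\quad m(Lr^\gamma t)\le e^{-r}\quad\text{for all }r\ge1 .
\end{equation}
In particular, all moments of $\phi$ with respect to $\nu$ are finite.

\subsection*{Step 4: the dimension}

Let $V$ be the span of the support of $\phi_*\nu$, and let $d=\dim V$. By \eqref{eq:sizes}, $\mu(\phi^{-1}(V))\ge\eta^{O(1)}$. It remains to bound $d$, and we may assume $d\ge1$. We use the fact that short linear relations force large inner products, which is also the basis of rank bounds for real locally correctable codes \cite{dsw}.

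Give $V$ the inner product for which $\int\langle u,\phi\rangle^2\,d\nu=|u|^2$ for all $u\in V$. By Chebyshev's inequality and \eqref{eq:tails}, every unit vector $u$ satisfies
\begin{equation}
\label{eq:isotropic}
 \nu\big\{|\langle u,\phi\rangle|>L\kappa^{-1/2}r^\gamma\big\}\le e^{-r}\qquad(r\ge1).
\end{equation}
Hence $\int\langle u,\phi\rangle^4\,d\nu\ll1$. Expanding in an orthonormal basis gives $\int|\phi|^2\,d\nu=d$ and $\int|\phi|^4\,d\nu\ll d^2$. By Paley--Zygmund, $\nu\{|\phi|\ge\sqrt d/2\}\gg1$. By \eqref{eq:lower}, some vertex $\omega$ has
\[
 \PP\big(|\phi(x_\omega)|\ge\sqrt d/2\big)\gg1 .
\]

Fix a $(j+1)$-face through $\omega$. On $\Omega_n$, the vector $\phi(x_\omega)$ is a signed sum of the values of $\phi$ at the other $2^{j+1}-1$ vertices of this face. Take the inner product with $\phi(x_\omega)/|\phi(x_\omega)|$. We find that, for some $\omega'\ne\omega$, the event
\[
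 \phi(x_\omega)\ne0,\qquad\Big|\Big\langle\frac{\phi(x_\omega)}{|\phi(x_\omega)|},\phi(x_{\omega'})\Big\rangle\Big|>2^{-j-2}\sqrt d
\]
has $\PP$-probability $\gg1$.

Under $\mu^{[n]}$, however, $x_\omega$ and $x_{\omega'}$ are independent. Moreover $\PP\le\alpha^{-n-1}\mu^{[n]}$ by \eqref{eq:sizes}, and the restriction of $\mu$ to $B_{\omega'}$ is at most $2^n\nu$. Therefore
\[
 1\ll\alpha^{-n-1}\sup_{|u|=1}\nu\big\{|\langle u,\phi\rangle|>2^{-j-2}\sqrt d\big\}.
\]
Compare this with \eqref{eq:isotropic}, taking $r$ to be a sufficiently large constant multiple of $\log(1/\eta)$. It follows that $2^{-j-2}\sqrt d<L\kappa^{-1/2}r^\gamma$. By \eqref{eq:gamma}, $d\ll\log^{j+\eps}(1/\eta)$.\qed

\section{An example}
\label{sec:example}

We finish by checking that the dimension in Theorem \ref{thm:main} is optimal apart from the $\eps$. The obstruction remains if we allow non-periodic nilsequences and any positive correlation.

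\begin{proposition}
Let $s\ge1$, and let $\delta$ be sufficiently small in terms of $s$. Let $K,\eta>0$, and let $\cM$ be a finite collection of $s$-step nilmanifolds of dimension at most $m$, with filtrations of degree $s$. Suppose that, for every $N$, each $1$-bounded $f$ on $\ZZ/N\ZZ$ with $\|f\|_{U^{s+1}}\ge\delta$ has correlation at least $\eta$ on $\{0,\dots,N-1\}$ with a $1$-bounded $K$-Lipschitz polynomial nilsequence on a member of $\cM$. Then $m\gg_s\log^{s-1}(1/\delta)$.
\end{proposition}

\begin{proof}
Fix an integer $M>4s/\eta$. Let $N=LM^d$, where $d$ is chosen below and $L\to\infty$. Write each $0\le x<N$ as
\[
 x=y+L(a_1+Ma_2+\dots+M^{d-1}a_d),\qquad0\le y<L,\quad0\le a_i<M .
\]
Put $D=\binom d{s-1}$. For $\theta\in(\RR/\ZZ)^D$ let $P_\theta(a)=\sum_{|S|=s-1}\theta_S\prod_{i\in S}a_i$. Define $f_\theta(x)=e(yP_\theta(a))$ if $y<L/2$ and all $a_i<M/2$, and $f_\theta(x)=0$ otherwise.

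Adding two points of the support produces no carries. So a parallelepiped in the support is a parallelepiped in each digit. The phase has degree at most $s$ in the digits, so each $(s+1)$-dimensional parallelepiped in the support contributes $1$ to the Gowers sum. Counting them digit by digit gives $\|f_\theta\|_{U^{s+1}}\ge c_s^{d+1}$, where $c_s>0$ depends only on $s$. We may therefore choose $d\gg_s\log(1/\delta)$ such that every $f_\theta$ has norm at least $\delta$.

Suppose a $1$-bounded function $\psi$ has correlation at least $\eta/2$ with $f_\theta$. Then, for a proportion at least $\eta/4$ of the $a$, the value $P_\theta(a)$ lies in
\[
 E_a=\Big\{\xi\in\RR/\ZZ:\Big|\frac1L\sum_{0\le y<L/2}\overline{\psi(y,a)}\,e(y\xi)\Big|\ge\eta/4\Big\}.
\]
By Parseval's identity, $E_a$ has measure at most $16/(\eta^2L)$. By the Schwartz--Zippel lemma and the choice of $M$, no non-zero polynomial of degree $s-1$ vanishes on all these $a$. So $D$ of them have linearly independent vectors $(\prod_{i\in S}a_i)_S$. At any $D$ points with this property, the values $P_\theta(a)$ are independent and uniform when $\theta$ is uniform. Thus a given $\psi$ has correlation at least $\eta/2$ with $f_\theta$ only for a set of $\theta$ of measure at most
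\[
 M^{dD}\big(16/(\eta^2L)\big)^D=O(N^{-D}).
\]
Here and below, the constants in $O(\cdot)$ may depend on everything except $L$.

Now we count nilsequences on a member $G/\Gamma$ of $\cM$. The group $\poly(\ZZ,\Gamma)$ is cocompact in $\poly(\ZZ,G)$ by \cite[Lemma C.1]{gtz}. So we need only consider maps $p$ for which $\log p$ is a polynomial of degree at most $s$ with bounded coefficients. There are at most $(s+1)m$ real coefficients. If those of $p$ and $p'$ differ by at most $N^{-s^2-1}$, then the Baker--Campbell--Hausdorff formula shows that $p(x)p'(x)^{-1}$ is within $O(1/N)$ of the identity for $0\le x<N$.

Take also a finite net of Lipschitz functions. For large $L$ we obtain $O(N^{(s^2+1)(s+1)m})$ functions, each $1$-bounded, that approximate all the allowed nilsequences uniformly to within $\eta/2$. Every $f_\theta$ has correlation at least $\eta/2$ with one of them. Letting $L\to\infty$ gives $(s^2+1)(s+1)m\ge D\gg_s\log^{s-1}(1/\delta)$.
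\end{proof}

\end{document}
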